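\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbf A}}
\renewcommand{\P}{{\mathbf P}}

\begin{document}

\title[Almost diagonal cubic hypersurfaces]{Retract rationality and Chow groups of almost diagonal cubic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth complex cubic hypersurface in $\P^n$, $n\geq 3$, given by a sum of forms in separated variables, is retract rational as soon as one summand is ternary or there are at least four summands. When no summand has more than three variables, its group $CH_i$ is universally trivial for $n\geq 4i+3$. Once $3$ is inverted, this holds in the optimal range $n\geq 3i+3$. Fermat cubics show that $3$ has to be inverted.
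\end{abstract}

\maketitle

\section*{Introduction}

Given a projective variety $X\subset\P^n$ over a field, we write $CH_i(X)$ for its Chow group of cycles of dimension $i$, and $A_i(X)$ for the kernel of the degree map $CH_i(X)\to\Z$. A smooth complex $X$ is universally $CH_0$-trivial when $A_0(X_F)=0$ for all fields $F\supset\C$.

An integral variety $X$ is called retract rational when the identity map of some dense open subset of $X$ factors through an open subset of an affine space. For smooth projective complex varieties, stable rationality implies retract rationality, which implies universal $CH_0$-triviality \cite[Lemme 1.5]{CTP}. Neither implication can be reversed, even for unirational varieties (\cite{GLX}, \cite[Thm.~1.3]{FL}).

Let $X\subset\P^n_\C$, $n\geq3$, be a smooth cubic hypersurface. Voisin \cite{V} showed that many such $X$ of dimension $3$ or $4$ are universally $CH_0$-trivial. Engel, de Gaay Fortman and Schreieder \cite{EGS} proved that the very general cubic threefold is not. Yang, Yu and Zhu \cite{YYZ} found cubic threefolds which are unirational of degree $3$. Tschinkel and Zhang \cite{TZ} recently wrote down special equations which define stably rational smooth cubics in each dimension at least $3$.

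As in \cite{CT}, we say that $X$ is of type $(a_1,\dots,a_r)$ if its equation is a sum of $r$ forms in disjoint sets of $a_1,\dots,a_r$ variables, with all $a_j\geq1$. We call $X$ almost diagonal if one can take all $a_j\leq3$. Colliot-Th\'el\`ene \cite[Th\'eor\`eme 2.8]{CT} proved that almost diagonal cubics are universally $CH_0$-trivial. Fiammengo and L\"uders \cite[Prop.~8.1]{FL} showed that one ternary summand is enough for this conclusion.

\medskip

We strengthen Colliot-Th\'el\`ene's theorem in two directions. The first is birational (Theorem~\ref{main1}): {\it A smooth cubic hypersurface in $\P^n_\C$, $n\geq3$, of type $(a_1,\dots,a_r)$ is retract rational if some $a_j$ equals $3$, or if $r\geq4$, or if all $a_j$ are at most $4$ and the type is not $(4,1)$.}

\medskip

In particular all almost diagonal cubics are retract rational. The case $r\geq4$ holds over any field of characteristic zero over which the cubic contains a line.

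\medskip

The second direction concerns cycles of positive dimension (Theorem~\ref{main2}): {\it Let $X\subset\P^n_\C$ be a smooth almost diagonal cubic and $F\supset\C$ a field. Then $CH_i(X_F)=\Z$ if $n\geq4i+3$, and $A_i(X_F)$ is a $3$-primary torsion group if $n\geq3i+3$.}

\medskip

The case $i=0$ is the theorem of \cite{CT}. For comparison, the results of \cite{ELV} apply to all cubics, but they use rational coefficients and a bound on $n$ which is quadratic in $i$. The range $n\geq3i+3$ is the largest that Hodge theory allows, and one could hope that $A_i(X_F)$ vanishes throughout it. Theorem~\ref{main3} shows that this is false.

\medskip

We do not settle whether almost diagonal cubics of odd dimension are stably rational, nor whether the bound $4i+3$ is optimal for every $i$.

\section{Reminders}

Let $k$ be a field of characteristic zero, $X\subset\P^n_k$, $n\geq3$, a smooth cubic hypersurface, and $F$ an extension of $k$. If $X(F)\neq\emptyset$, then $X_F$ is unirational over $F$ \cite[Thm.~1]{K2}.

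If $x\neq y$ are points of $X$ and the line $xy$ does not lie on $X$, we denote by $x\circ y$ the third point where it meets $X$. This defines a morphism on an open subset of $X\times X$. Given $x\in X(F)$, let $X_x$ be the set of $y$ such that the line $xy$ meets $X$ in three distinct points. Projection from $x$ has degree $2$, so $X_x$ is a dense open subset of $X_F$. The map $y\mapsto x\circ y$ is an involution of $X_x$.

For $x,y\in X(F)$, write $x\sim y$ if there is an $F$-morphism $\gamma:\P^1_F\to X_F$ with $\gamma(0)=x$ and $\gamma(1)=y$. As $X$ is projective, a rational map defined at $0$ and $1$ suffices. The next two statements belong to Manin's theory of $R$-equivalence \cite[Chap.~II]{M}. We prove them in the form that we need.

\begin{prop}\label{manin}
{\rm (i)} The relation $\sim$ is an equivalence relation, and each class $[x]$ is Zariski dense in $X_F$.

{\rm (ii)} There is a commutative law $\circ$ on the set of classes such that $[x]\circ[y]=[x\circ y]$ whenever $x\circ y$ is defined. It satisfies $a\circ(a\circ b)=b$.
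\end{prop}

\begin{proof}
(i) Reflexivity and symmetry are clear. Let $\gamma_1$ join $x$ to $y$ and let $\gamma_2$ join $y$ to $z$. By unirationality there is $c\in X(F)$ with $c\in X_y\cap X_z$ and $y\circ c\in X_x$. The rational map
$$t\longmapsto \bigl(\gamma_1(t)\circ(y\circ c)\bigr)\circ\bigl(c\circ\gamma_2(t)\bigr)$$
is defined at $0$ and $1$, with values $x$ and $z$. This proves transitivity.

Let $\varphi:\A^m_F\dashrightarrow X_F$ be dominant, and choose $u_0\in\A^m(F)$ with $\varphi(u_0)\in X_x$. The map $u\mapsto(x\circ\varphi(u_0))\circ\varphi(u)$ is dominant and takes the value $x$ at $u_0$. Its values at $F$-points all lie in $[x]$, which is therefore dense.

(ii) Suppose that $x\circ y$ and $x'\circ y'$ are defined, that $\gamma_1$ joins $x$ to $x'$ and that $\gamma_2$ joins $y$ to $y'$. Then $t\mapsto\gamma_1(t)\circ\gamma_2(t)$ joins $x\circ y$ to $x'\circ y'$. By density, any two classes have representatives $x,y$ with $y\in X_x$. Hence the law is well defined, and the identity follows from $x\circ(x\circ y)=y$.
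\end{proof}

\begin{lem}\label{line}
Suppose that $X$ contains a $k$-line $\ell$, and let $0$ be the class containing $\ell(F)$. Then $a\circ b=0$ if and only if $a=b$.
\end{lem}

\begin{proof}
Fix $o\in\ell(k)$. For $x$ in a dense open subset of $X$, the plane spanned by $\ell$ and $x$ cuts $X$ along $\ell$ and a smooth conic through $x$. Choose such an $x$ in the class $a$, with $x\in X_o$. The conic is isomorphic to $\P^1_F$ and also contains $o\circ x$. Thus $a\circ0=a$. By Proposition~\ref{manin}(ii), the equation $a\circ b=0$ is equivalent to $b=a\circ0$.
\end{proof}

The last two lemmas are standard, and serve only in Section~\ref{cycles}.

\begin{lem}\label{fibration}
Let $U\to B$ be a morphism of schemes of finite type over a field, and $p$ a prime. If $CH_j(U_b)[1/p]=0$ for all $j\leq i$ and all points $b\in B$, closed or not, then $CH_i(U)[1/p]=0$.
\end{lem}

\begin{proof}
Let $Z\subset U$ be integral of dimension $i$, and let $b$ be the image of its generic point. A power of $p$ kills the class of $Z_b$ on $U_b$. Hence that multiple of $Z$ is rationally equivalent to a cycle whose image in $B$ has smaller dimension. We conclude by induction on this dimension.
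\end{proof}

\begin{lem}\label{hodge}
Let $Y$ be a smooth connected projective variety over an algebraically closed field of any characteristic. Suppose that its diagonal is rationally equivalent to $\sum_j\alpha_j\times\beta_j+\Gamma$, where the $\alpha_j,\beta_j$ are cycles on $Y$ and $\Gamma$ is supported on $Z\times Y$, with $Z$ closed of codimension $>i$. Then $H^q(Y,\Omega^p_Y)=0$ for $q\leq i$ and $p\neq q$.
\end{lem}

\begin{proof}
Hodge cohomology with supports has cycle classes, products, pull-backs and proper push-forwards, so that Chow correspondences act on $H^q(Y,\Omega_Y^p)$ by $\xi\mapsto{\rm pr}_{1*}({\rm cl}(\cdot)\cup{\rm pr}_2^*\xi)$, the diagonal acting as the identity \cite[\S\S2--3]{CR}. A product $\alpha_j\times\beta_j$ acts as zero when $p\neq q$. The action of $\Gamma$ factors through $H^q_Z(Y,\Omega_Y^p)$, which vanishes for $q\leq i$ because $Y$ is smooth and $\Omega_Y^p$ is locally free.
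\end{proof}

\section{Retract rational cubic hypersurfaces}

In this section $k$ has characteristic zero and $X\subset\P^n_k$, $n\geq3$, is a smooth cubic hypersurface with equation $\Phi=0$. We set $K=k(X)$ and denote by $\eta\in X(K)$ the generic point. The letter $\omega$ stands for a primitive cube root of unity.

We shall twice descend a rational curve from a quadratic extension by composing it with its conjugate under the law $\circ$. This device is classical; see for instance \cite{K2,K3}.

\begin{prop}\label{criterion}
If $\eta\sim o$ in $X(K)$ for some $o\in X(k)$, then $X$ is retract rational over $k$.
\end{prop}

\begin{proof}
Projection from $o$ makes $K$ a quadratic extension of $K_0=k(\P^{n-1})$. Denote conjugation by a bar, so that $\bar\eta=o\circ\eta$. Write $K=K_0(\theta)$ with $\bar\theta=-\theta$. After a change of parameter we have a morphism $\gamma:\P^1_K\to X_K$ with $\gamma(\theta)=\eta$ and $\gamma(-\theta)=o$. Its conjugate satisfies $\bar\gamma(-\theta)=\bar\eta$. Hence the rational map $\rho(t)=\gamma(t)\circ\bar\gamma(t)$ is defined at $t=-\theta$, and
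$$\rho(-\theta)=o\circ\bar\eta=\eta.$$
Since $\rho$ is invariant under conjugation, it comes from a morphism $\A^1_{K_0}\to X$. Thus the generic point of $X$ factors as ${\rm Spec}\,K\to\A^1_{K_0}\to X$. The scheme $\A^1_{K_0}$ is a localization of $\A^n_k$. Spreading out, we get dense open sets $U\subset X$ and $V\subset\A^n_k$ and morphisms $U\to V\to X$ whose composite is the inclusion. It remains to replace $V$ by the inverse image of $U$.
\end{proof}

\begin{lem}\label{curve}
Suppose that $X$ contains a $k$-line. Let $F\supset k(\omega)$ be a field and let $C\subset X_F$ be a smooth plane section, with equation
$$ar^3+bs^3+ct^3+e\,rst=0$$
in suitable coordinates on its plane. Put $\tau(r,s,t)=(r,\omega s,\omega^2t)$. Then $P\sim\tau P$ in $X(F)$ for every $P\in C(F)$ with nonzero coordinates.
\end{lem}

\begin{proof}
Recall that such a curve is smooth if and only if
\begin{equation}\label{smooth}
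abc\,(27abc+e^3)\neq0.
\end{equation}
In particular $\tau$ has no fixed point on $C$. So it is a translation of order $3$, and the divisors $\tau P+\tau^2P$ and $2P$ are linearly equivalent. Let $Q=\tau P\circ\tau^2P$. Then $2P+Q$ is cut out by a line. The points $P,\tau P,\tau^2P$ are not collinear, so $Q\neq P$. Hence $P\circ Q$ is defined and equals $P$. Proposition~\ref{manin} and Lemma~\ref{line} give
$$[\tau P]\circ[\tau^2P]=[Q]=[P]\circ[P]=0,$$
and therefore $\tau P\sim\tau^2P$. Now replace $P$ by $\tau^2P$.
\end{proof}

\begin{prop}\label{surface}
Suppose that $X$ contains a $k$-line $\ell$. Suppose that $\eta$ is represented by a sum of linearly independent vectors $v_1,\dots,v_4\in K^{n+1}$ such that
$$\Phi(t_1v_1+\dots+t_4v_4)=c_1t_1^3+c_2t_2^3+c_3t_3^3+e\,t_1t_2t_3+c_4t_4^3,\qquad c_4\neq0,$$
and that the sections $t_4=t_1$ and $t_4=t_2$ of this cubic surface are smooth. Then $X$ is retract rational over $k$.
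\end{prop}

\begin{proof}
Work over $K'=K(\omega)$, in the coordinates $t_j$. Put
$$\eta=(1,1,1,1),\qquad\eta'=(1,1,1,\omega),\qquad\eta''=(1,1,1,\omega^2),\qquad P=(1,\omega^2,\omega,1).$$
Lemma~\ref{curve}, applied to the section $t_4=t_1$ with coordinates $(t_1,t_2,t_3)$, gives $P\sim\eta$. The point $P$ also lies on the section $t_4=\omega t_2$. This section is smooth, as it has the same equation in $(t_1,t_2,t_3)$ as the section $t_4=t_2$. There the lemma gives $P\sim\eta'$. Thus $\eta\sim\eta'$ in $X(K')$. Exchanging $\omega$ and $\omega^2$ gives $\eta\sim\eta''$.

On the line $t_1=t_2=t_3$ the equation becomes $c_4(t_4^3-t_1^3)=0$, so that $\eta=\eta'\circ\eta''$. If $K'=K$, we get $[\eta]=[\eta]\circ[\eta]=0$.

If $K'\neq K$, let a bar denote conjugation in $K'/K$. It exchanges $\eta'$ and $\eta''$. The plane spanned by $\ell$ and $\eta$ cuts $X_K$ along $\ell$ and a smooth conic through $\eta$. On this conic choose a $K'$-point $p\notin\ell$ with $p\neq\bar p$. Then $p\circ\bar p\in\ell(K)$, and $p\sim\eta\sim\eta'$ in $X(K')$. Let $\gamma$ join $\eta'$ to $p$. The map $t\mapsto\gamma(t)\circ\bar\gamma(t)$ is defined over $K$ and joins $\eta$ to $p\circ\bar p$.

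In both cases $\eta$ is equivalent in $X(K)$ to the points of $\ell(k)$, and Proposition~\ref{criterion} applies.
\end{proof}

\begin{theo}\label{anyfield}
Let $k$ be a field of characteristic zero. Let $X$ be a smooth cubic hypersurface over $k$ with equation
$$f_1(x)+f_2(y)+f_3(z)+T(x,y,z)+g(w)=0,$$
where $x,y,z,w$ are disjoint nonempty sets of variables and $T$ is a trilinear form, possibly zero. If $X$ contains a $k$-line, then $X$ is retract rational over $k$.
\end{theo}

\begin{proof}
Smoothness forces $f_1,f_2,f_3,g$ to be nonzero. A nonzero form which omits one of the four sets of variables is not divisible by $\Phi$, so it does not vanish at $\eta$.

Let $v_1,\dots,v_4$ be the four components of a vector $(x,y,z,w)$ representing $\eta$. In the notation of Proposition~\ref{surface} we have $(c_1,c_2,c_3,c_4,e)=(f_1,f_2,f_3,g,T)$, and $c_4\neq0$. At $\eta$ we have $c_1+c_4=-(f_2+f_3+T)$. By \eqref{smooth}, the section $t_4=t_1$ is smooth provided that the form
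$$f_2f_3\,(f_2+f_3+T)\,\bigl(27f_2f_3(f_2+f_3+T)-T^3\bigr)$$
does not vanish at $\eta$. This form omits $w$, and setting $x=0$ shows that it is nonzero. The section $t_4=t_2$ is handled by exchanging $x$ and $y$.
\end{proof}

\begin{rema}
A diagonal cubic form in $7$ variables over $\Q$ has a nontrivial zero \cite{B}. A diagonal cubic hypersurface over $\Q$ in at least $14$ variables therefore contains a $\Q$-line. If it is smooth, it is retract rational over $\Q$.
\end{rema}

\begin{theo}\label{main1}
A smooth cubic hypersurface $X\subset\P^n_\C$, $n\geq3$, of type $(a_1,\dots,a_r)$ is retract rational in each of the following cases:

{\rm (i)} $r\geq4$;

{\rm (ii)} some $a_j$ equals $3$;

{\rm (iii)} $r=3$ and some $a_j$ equals $2$ or $4$;

{\rm (iv)} all $a_j$ are at most $4$, and the type is not $(4,1)$ up to order.
\end{theo}

\begin{proof}
The hypersurface $X$ contains a line, and each summand is a nonsingular form.

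(i) Group the summands into four and apply Theorem~\ref{anyfield} with $T=0$.

(ii) Put the ternary summand in Hesse form $x^3+y^3+z^3+\lambda xyz$ and apply Theorem~\ref{anyfield}.

(iii) A nonsingular binary cubic form is a sum of two cubes, so the case $a_j=2$ follows from (i). Let now $\Phi=f(x)+g(y)+h(z)$ with $x\in\C^4$. Two skew lines on the surface $f=0$ give a decomposition $x=u+u'$ for which
$$f(ru+su')=Ar^2s+Brs^2=\frac{(Ar-\omega Bs)^3-(Ar-\omega^2Bs)^3}{3(\omega^2-\omega)AB}.$$
Here $A$ and $B$ are forms of bidegrees $(2,1)$ and $(1,2)$ in $(u,u')$. Both are nonzero, since the surface is smooth. Let $(x,y,z)$ represent $\eta$. On the $K$-vector space spanned by $u$ and $u'$, take the coordinates
$$t_1=\frac{Ar-\omega Bs}{A-\omega B},\qquad t_2=\frac{Ar-\omega^2Bs}{A-\omega^2B},$$
and let $v_1,v_2$ be the corresponding basis. Then $v_1+v_2=x$. With $v_3=y$ and $v_4=z$, we obtain the diagonal surface $\sum c_jt_j^3=0$, where $c_3=g(y)$, $c_4=h(z)$, and $c_1,c_2$ are nonzero rational functions of $x$, homogeneous of degree $3$. The functions $c_j$, $c_1+c_4$ and $c_2+c_4$ are nonzero and each omits one of $x,y,z$. So none of them vanishes at $\eta$, and Proposition~\ref{surface} applies.

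(iv) The types not already covered are $(4)$, $(2,2)$, $(4,2)$ and $(4,4)$. A nonsingular cubic form in $2$ or $4$ variables vanishes on two complementary subspaces of half the dimension, and so does a sum of such forms. It is classical that $X$ is then rational (see \cite[Remarque 2.3]{CT}).
\end{proof}

\begin{rema}
The cubics of type $(4,1)$ are the cyclic triple covers of $\P^3_\C$ branched along a smooth cubic surface. Theorem~\ref{anyfield} covers those with equation $f(x_0,x_1)+y^3+z^3+l(x_0,x_1)yz+w^3=0$, where $l$ is linear. We do not know whether the very general cubic of type $(4,1)$ is universally $CH_0$-trivial.
\end{rema}

\section{Cycles on almost diagonal cubic hypersurfaces}\label{cycles}

From now on $F$ denotes a field containing $\C$. We first invert $2$, and then $3$. For $i=0$, the next proposition reflects the well known relation $2A_0(X_F)=0$. Chow groups of quadric fibrations with rational coefficients are studied by similar arguments in \cite{Vi}.

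\begin{prop}\label{invert2}
If a smooth cubic hypersurface $X\subset\P^n_\C$ contains a linear space $\Lambda$ of dimension $2i+1$, then $A_i(X_F)[1/2]=0$ for every $F$.
\end{prop}

\begin{proof}
Let $q$ be a polynomial of degree at most $2$ in $m$ variables over a field of characteristic zero, and let $V(q)\subset\A^m$ be its zero locus. We claim that
$$CH_j(V(q))[1/2]=0\quad\text{if } 2j+2\leq m.$$
This is trivial for $j<0$, and we argue by induction on $j$. Note that $j<m-1$. By a norm argument, we are free to make quadratic extensions of the ground field. If the quadratic part of $q$ has rank at most $1$, then $V(q)_{\rm red}$ becomes a disjoint union, possibly empty, of affine spaces of dimension at least $m-1$, and the claim holds. Otherwise we may assume that $q=x_1x_2+q'(x_3,\dots,x_m)$. The part of $V(q)$ where $x_1\neq0$ is open in $\A^{m-1}$, so its group $CH_j$ vanishes. The remaining part is $\A^1\times V(q')$, whose group $CH_j$ is $CH_{j-1}(V(q'))$. The claim follows from the localization sequence.

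Now project $X_F\setminus\Lambda_F$ from $\Lambda$. Each fibre has the form $V(q)$ with $m=2i+2$. By Lemma~\ref{fibration}, $CH_i(X_F\setminus\Lambda_F)[1/2]=0$. Hence $CH_i(X_F)[1/2]$ is generated by the class of a linear subspace of $\Lambda$, and the degree is injective on it.
\end{proof}

The next proof uses the covering of Shioda and Katsura \cite{SK}, as does \cite{CT}.

\begin{prop}\label{invert3}
Let $X\subset\P^n_\C$ be a smooth cubic hypersurface of type $(3,\dots,3,a)$, where $a\geq1$ is preceded by $i+1$ entries equal to $3$. Then $A_j(X_F)[1/3]=0$ for every $j\leq i$ and every $F$.
\end{prop}

\begin{proof}
In this proof all varieties are taken over $F$ and all Chow groups are tensored with $\Z[1/3]$. Let $H$ be the hyperplane class. The assertion amounts to saying that $CH_j(X)$ is generated by a linear section of dimension $j$, whose degree is $3$.

We use induction on $i$. The case $i=0$ follows from Theorem~\ref{main1}(ii). Let $i\geq1$. Only $j=i$ needs proof. Write the equation as $h(x)+g(y)=0$, with $h$ the first ternary summand, and consider the smooth cubics
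$$E:\ h=0,\qquad S:\ h=t^3,\qquad W:\ g=0,\qquad Y:\ g+t^3=0.$$
By induction, the assertion holds for $W$ and $Y$ in dimensions $j\leq i-1$, over every field. We regard $E$ and $W$ as the subvarieties $y=0$ and $x=0$ of $X$. Let $J\subset X$ be their join, defined by $h=g=0$.

We first show that $CH_i(X\setminus J)=0$. Put $S^\circ=S\setminus E=\{h=1\}$ and $Y^\circ=Y\setminus W=\{g=-1\}$. The natural map $S^\circ\times Y^\circ\to X\setminus J$ is finite \'etale of degree $3$, so it suffices to show that $CH_i(S^\circ\times Y^\circ)=0$. As $S$ is the blow-up of $\P^2$ in six complex points, $CH_i(S\times Y^\circ)$ is generated by products $\alpha\times\beta$, where $\alpha$ is the class of $S$, of a curve, or of a chosen complex point of $E$. In the last case the product restricts to zero on $S^\circ\times Y^\circ$. In the other cases $\beta\in CH_j(Y^\circ)$ with $j\leq i-1$. This group vanishes, since $CH_j(Y)$ is generated by a linear section contained in $W$.

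Next we show that $CH_i(J\setminus W)=0$. The fibres of the projection $J\setminus W\to E$ are copies of the affine cone $\widehat W$ over $W$, over various fields. The class of the vertex in $CH_0(\widehat W)$ is zero, as it lies on an affine line. The complement of the vertex is the $\mathbf G_m$-bundle attached to $\mathcal O_W(-1)$. Hence
$$CH_j(\widehat W)=CH_{j-1}(W)/H\cdot CH_j(W).$$
Since $i\leq\dim W$, this group is zero for $j\leq i$, and Lemma~\ref{fibration} applies.

So $CH_i(X)$ is generated by subvarieties $Z\subset W$. Let $Z'\subset X$ be the cone over such a $Z$ with vertex a complex point of $E$. Then $[Z]=H\cdot[Z']$. If $\iota:X\to\P^n$ is the inclusion, we get $3[Z]=\iota^*\iota_*[Z']$, which is a multiple of the class of a linear section.
\end{proof}

\begin{theo}\label{main2}
Let $X\subset\P^n_\C$ be a smooth almost diagonal cubic hypersurface, and let $F\supset\C$ be a field.

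{\rm (i)} If $n\geq3i+3$, then $A_i(X_F)$ is a $3$-primary torsion group.

{\rm (ii)} If $n\geq4i+3$, then the degree map $CH_i(X_F)\to\Z$ is an isomorphism.
\end{theo}

\begin{proof}
After diagonalizing the binary summands, we may assume that each summand has one or three variables.

(i) Group the summands in one variable by threes. As there are at least $3i+4$ variables, Proposition~\ref{invert3} applies.

(ii) We check that the equation vanishes on a vector subspace of dimension $\lfloor(n+1)/2\rfloor$. A form of type $(1,1)$ vanishes on a subspace of dimension $1$. A form of type $(3,1)$ vanishes on a subspace of dimension $2$, since cubic surfaces contain lines. For $h(x)+h'(y)$ of type $(3,3)$, take subspaces $L$ and $L'$ of dimension $2$ on which $h(x)=t^3$ and $h'(y)=-t^3$ respectively. Their fibre product over the coordinate $t$ has dimension $3$ and embeds in the space of $(x,y)$, and $h+h'$ vanishes on it (compare \cite[Remarque 2.4]{CT}). Now pair off the summands. If a ternary summand is left over, add one of its nontrivial zeros.

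Thus $X$ contains a linear space of dimension $2i+1$. In particular the degree map is onto. By Proposition~\ref{invert2} and by (i), its kernel is both $2$-primary and $3$-primary torsion.
\end{proof}

\begin{rema}\label{optimal}
The range in (i) cannot be enlarged. Let $n\geq4$ and $q=\lfloor n/3\rfloor$. By Griffiths' description of the cohomology of hypersurfaces, $H^{n-1-q,q}(X)\neq0$, and $n-1-q\neq q$. If $A_j(X)\otimes\Q$ were zero for all $j\leq q$, then $H^{p,q}(X)$ would vanish for all $p\neq q$ \cite[Thm.~10.31]{V2}. Hence $A_q(X)\otimes\Q\neq0$.
\end{rema}

We finally show that the torsion in (i) does occur. The proof adapts to higher cohomology the method of Koll\'ar \cite{K1} and Totaro \cite{T}, which uses differential forms on inseparable covers.

\begin{theo}\label{main3}
Let $i\geq1$ and $n=3i+3$, and let $X\subset\P^n_\C$ be the Fermat cubic. There exist a field $F\supset\C$ and an integer $j\leq i$ such that $A_j(X_F)\neq0$.
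\end{theo}

\begin{proof}
Put $d=\dim X=3i+2$. We construct a reduction of $X$ modulo $3$, with a resolution $Y$, and compute $H^i(Y,\Omega_Y^{2i+1})$ in two ways.

\smallskip
{\it The reduction.} Identify $\C$ with an algebraic closure of $\Q_3$, and let $\pi^3=3$. Put
$$s=x_0+\dots+x_d,\qquad f=(x_0^3+\dots+x_d^3-s^3)/3\in\Z[x_0,\dots,x_d].$$
Substituting $x_n=\pi t-s$ and dividing by $3$ turns the Fermat equation into
$$t^3+f+\pi s^2t-\pi^2st^2=0.$$
Its reduction is the cubic $X_0:\ t^3+f=0$ over $\overline{\mathbb F}_3$. Since $\partial f/\partial x_a=x_a^2-s^2$, the singular locus $\Sigma$ of $X_0$ consists of the finitely many points with $x_a=\pm s\neq0$ for all $a$. At such a point, a vector $v$ in the kernel of the Hessian of $f$ satisfies $x_av_a=s\sum_bv_b$ for all $a$, so it is proportional to $x$. Thus $f(1,x_1,\dots,x_d)$ has a nondegenerate critical point there. After a translation, the local equation of $X_0$ is
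$$t^3+q(u_1,\dots,u_d)+c(u_1,\dots,u_d)=0,$$
with $q$ a nondegenerate quadratic form and $c$ a cubic form.

Let $B$ be the blow-up of $\P^n$ along $\Sigma$, let $Y\subset B$ be the strict transform of $X_0$, and let $D\subset Y$ be the exceptional divisor. Each component of $D$ is a quadric cone $q=0$ with a point as vertex. Near that vertex $Y$ has equation $t+q(u')+t\,c(u')=0$. So $Y$ is smooth, with normal bundle $N=\mathcal O_Y(3H-2D)$ in $B$. Put $U=X_0\setminus\Sigma=Y\setminus D$.

\smallskip
{\it Vanishing.} Suppose that $A_j(X_F)=0$ for all $j\leq i$ and all $F$. Choose linear spaces $L_j\subset X$ of dimension $j$, for $j\leq i$. Consider a $d$-cycle supported on $Z\times X$, with $Z$ of codimension at least $j$. Over the generic point of each component of $Z$ of codimension $j$, it is rationally equivalent to a multiple of $L_j$. Starting from the diagonal and using this for $j=0,\dots,i$, in the manner of Bloch and Srinivas, we obtain
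$$\Delta_X=\sum_{j\leq i}\alpha_j\times L_j+\Gamma\quad\text{in } CH_d(X\times X),$$
where $\Gamma$ is supported on $Z\times X$ with $Z$ of codimension $>i$.

This relation is defined over a finite extension of $\Q_3$. Specialization \cite[\S20.3]{F} gives a relation of the same shape on $X_0\times X_0$. Restrict it to $U\times U$ and take closures in $Y\times Y$. This introduces an error term supported on $(D\times Y)\cup(Y\times D)$. As $D$ has a cellular decomposition, the error term is rationally equivalent to a sum of products of cycles \cite[Ex.~1.10.2]{F}. Lemma~\ref{hodge} now gives $H^i(Y,\Omega_Y^{2i+1})=0$.

\smallskip
{\it Non-vanishing.} On the chart $x_0\neq0$, put $u_a=x_a/x_0$ and $\varphi=f/x_0^3$. On $X_0$ the function $\varphi$ is a cube, so $d\varphi=0$. Hence the form
$$\theta_0=(-1)^a\,\frac{du_1\wedge\dots\wedge\widehat{du_a}\wedge\dots\wedge du_d}{\partial\varphi/\partial u_a}$$
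does not depend on $a$, and is regular on the part of $U$ in this chart. It is nonzero, because $t/x_0$ and the $u_b$, $b\neq a$, are \'etale coordinates where $\partial\varphi/\partial u_a\neq0$. On $\P^d$, the expressions $x_0^{d+1}du_1\wedge\dots\wedge du_d$ and $x_0^3\,d\varphi$ are independent of the chart, the first up to sign and the second because the characteristic is $3$. So $x_0^{d-2}\theta_0$ extends to a section $\theta$ of $\Omega_U^{d-1}(d-2)=\Omega_U^{3i+1}(3i)$.

Along a component of $D$, a wedge product of $d-1$ of the $du_b$ vanishes to order at least $d-2$. The function $\partial\varphi/\partial u_a$ vanishes to order exactly $1$, since its linear part at the singular point is nonzero. Thus $\theta$ vanishes along $D$ to order at least $d-3=3i-1$, which is at least $2i$ because $i\geq1$. We conclude that
$$0\neq\theta\in H^0(Y,\Omega_Y^{3i+1}\otimes N^{i}).$$

For $0\leq m\leq i-1$, put $p=3i+1-m$ and $r=i-m$, and consider the exact sequence
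$$0\to\Omega_Y^{p-1}\otimes N^{r-1}\to\Omega^p_B|_Y\otimes N^r\to\Omega^p_Y\otimes N^r\to0.$$
Its connecting map sends $H^m(\Omega_Y^p\otimes N^r)$ to $H^{m+1}(\Omega_Y^{p-1}\otimes N^{r-1})$. Applying these $i$ maps to $\theta$ in succession gives a class in $H^i(Y,\Omega_Y^{2i+1})$. To see that it is nonzero, it suffices to show that the connecting maps are injective over $U$. This follows if
$$H^m\bigl(U,\Omega^p_{\P^n}(3r)|_U\bigr)=0\qquad(0\leq m\leq i-1).$$
Since $X_0$ is Cohen--Macaulay, $\Sigma$ is finite and $m\leq d-2$, we may replace $U$ by $X_0$ here. It is then enough that $H^m(\P^n,\Omega^p(3r))$ and $H^{m+1}(\P^n,\Omega^p(3r-3))$ vanish. By Bott's formula, valid in every characteristic, $H^l(\P^n,\Omega^p(a))=0$ for $0<l<p$ and all $a$, and also for $l=0$ and $a\leq p$. We have $m+1<p$, and $3r<p$ when $m=0$. So both groups vanish.

Thus $H^i(Y,\Omega_Y^{2i+1})\neq0$, a contradiction.
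\end{proof}

\begin{rema}
For the Fermat cubic in $\P^n_\C$, $n\geq4$, let $i(n)$ be the least $i$ such that $A_i(X_F)\neq0$ for some $F$. Theorems~\ref{main2} and~\ref{main3} and Remark~\ref{optimal} give
$$\lfloor(n+1)/4\rfloor\leq i(n)\leq\lfloor(n-1)/3\rfloor.$$
The two bounds agree for $4\leq n\leq9$ and for $n=11,12,15$, so Theorem~\ref{main2}(ii) is sharp for these $n$. For example, the Fermat cubic fivefold acquires nonzero $3$-torsion in $CH_1$ over some field. The first case left open is $n=10$: is $CH_2$ of the Fermat cubic of dimension $9$ equal to $\Z$ over every field containing $\C$?
\end{rema}

\begin{thebibliography}{GLX}

\bibitem[B]{B} R.~C. Baker, {\it Diagonal cubic equations II}, Acta Arith. {\bf 53} (1989), 217--250.

\bibitem[CR]{CR} A. Chatzistamatiou and K. R\"ulling, {\it Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory {\bf 5} (2011), 693--775.

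\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, {\it $CH_0$-trivialit\'e universelle d'hypersurfaces cubiques presque diagonales}, Algebr. Geom. {\bf 4} (2017), 597--602. Statements are numbered as in the arXiv version.

\bibitem[CTP]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, {\it Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016), 371--397.

\bibitem[EGS]{EGS} P. Engel, O. de Gaay Fortman and S. Schreieder, {\it Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[ELV]{ELV} H. Esnault, M. Levine and E. Viehweg, {\it Chow groups of projective varieties of very small degree}, Duke Math. J. {\bf 87} (1997), 29--58.

\bibitem[FL]{FL} E. Fiammengo and M. L\"uders, {\it Stably $\mathbb A^1$-connected varieties that are not $\mathbb A^1$-connected}, arXiv:2612.25123.

\bibitem[F]{F} W. Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.

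\bibitem[GLX]{GLX} T. Gong, J. Liang and S. Xu, {\it Retract rational complex varieties that are not stably rational}, arXiv:2612.20331.

\bibitem[K1]{K1} J. Koll\'ar, {\it Nonrational hypersurfaces}, J. Amer. Math. Soc. {\bf 8} (1995), 241--249.

\bibitem[K2]{K2} J. Koll\'ar, {\it Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu {\bf 1} (2002), 467--476.

\bibitem[K3]{K3} J. Koll\'ar, {\it Looking for rational curves on cubic hypersurfaces}, in Higher-dimensional geometry over finite fields, IOS Press, 2008, 92--122.

\bibitem[M]{M} Yu.~I. Manin, {\it Cubic forms}, 2nd ed., North-Holland, 1986.

\bibitem[SK]{SK} T. Shioda and T. Katsura, {\it On Fermat varieties}, T\^ohoku Math. J. {\bf 31} (1979), 97--115.

\bibitem[T]{T} B. Totaro, {\it Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. {\bf 29} (2016), 883--891.

\bibitem[TZ]{TZ} Yu. Tschinkel and Z. Zhang, {\it Universal torsors over quartic del Pezzo surfaces and stable rationality}, arXiv:2608.20029.

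\bibitem[Vi]{Vi} C. Vial, {\it Algebraic cycles and fibrations}, Doc. Math. {\bf 18} (2013), 1521--1553.

\bibitem[V1]{V} C. Voisin, {\it On the universal $CH_0$ group of cubic hypersurfaces}, J. Eur. Math. Soc. {\bf 19} (2017), 1619--1653.

\bibitem[V2]{V2} C. Voisin, {\it Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[YYZ]{YYZ} S. Yang, X. Yu and Z. Zhu, {\it Nonrational varieties with unirational parametrizations of coprime degrees}, arXiv:2508.03623.

\end{thebibliography}

\end{document}
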